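\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\In}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\Kq}{K_q^{(r)}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title{The minimum degree threshold for hypergraph $F$-designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
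We show that for every fixed $r\ge3$, the minimum codegree threshold for $\Kq$-decompositions is $1-\Theta_r(\log q/q^{r-1})$. This proves the hypergraph Nash-Williams conjecture of Glock, K\"uhn and Osthus, with a logarithmic factor to spare, and matches the threshold for containing a single clique up to the implied constant.

More generally, let $F$ be any $r$-uniform hypergraph and let $\chi$ be its strong chromatic number. We prove that every large divisible hypergraph on $n$ vertices with minimum codegree at least $(1-c_r\log\chi/\chi^{r-1})n$ has an $F$-design. We also obtain $F$-designs in typical hypergraphs with parameters that are polynomial in $\chi$ and independent of the density.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
An \emph{$r$-graph} is a hypergraph whose edges all have size $r$. We identify it with its edge set, and write $\Kq$ for the complete $r$-graph on $q$ vertices. Given $r$-graphs $F$ and $G$, an \emph{$(F,\lambda)$-design of $G$} is a set of distinct copies of $F$ in $G$ which covers each edge of $G$ exactly $\lambda$ times. For $\lambda=1$ it is called an \emph{$F$-decomposition}.

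The \emph{link} of a set $S$ is $G(S):=\{e\sm S: S\In e\in G\}$. For $0\le i<r$, let $Deg(F)_i$ be the greatest common divisor of the numbers $|F(S)|$ with $|S|=i$. We call $G$ \emph{$(F,\lambda)$-divisible} if $Deg(F)_{|S|}$ divides $\lambda|G(S)|$ whenever $|S|<r$, and \emph{$F$-divisible} if this holds for $\lambda=1$. Without this property there can be no design.

For large complete hosts, divisibility is also sufficient. This is due to Wilson~\cite{W} for graphs, to Keevash~\cite{Ke} for hypergraph cliques, and to Glock, K\"uhn, Lo and Osthus~\cite{GKLO} for arbitrary $F$. Further proofs and extensions appear in~\cite{DP,Ke2,Ke3}. Here we ask how far from complete the host can be.

\subsection{$F$-designs in hypergraphs of large minimum degree}
Let $\delta(G)$ and $\Delta(G)$ be the minimum and maximum of $|G(S)|$ over all $(r-1)$-sets $S$. The \emph{decomposition threshold} $\delta_F$ is the infimum of all $\delta$ such that every large $F$-divisible $G$ with $\delta(G)\ge\delta|V(G)|$ has an $F$-decomposition. A \emph{fractional $F$-decomposition} is a non-negative weighting of the copies of $F$ in which every edge has total weight~$1$. The corresponding threshold, with no divisibility assumption, is $\delta_F^*$.

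For graph cliques both thresholds are $1-\Theta(1/q)$, see~\cite{GKLMO,Mo}. Delcourt and Postle~\cite{DP2} recently proved Nash-Williams' conjecture, which gives the value $3/4$ for triangles. For $r\ge3$, a construction based on~\cite{KMV} (see~\cite[Section~1.3]{GKLO}) gives arbitrarily large $\Kq$-free $r$-graphs $G$ with
\begin{equation}\label{eq:lower}
\delta(G)\ge\Big(1-b_r\frac{\log q}{q^{r-1}}\Big)|V(G)|,
\end{equation}
and Lo and Zhao~\cite{LZ} showed that this is the right order for forcing one clique.

In the other direction, \cite[Theorem~1.4]{GKLO} gives $1-\delta_F=\Omega_r(f^{-2r})$ when $F$ has $f$ vertices and is `weakly regular'. For general $F$, the bound in~\cite{GKLO} is doubly exponentially small in $f$. Glock, K\"uhn and Osthus~\cite[Conjecture~4.4]{GKO} conjectured that minimum degree $(1-\Theta_r(q^{1-r}))n$ suffices for cliques. This is known as the hypergraph Nash-Williams conjecture. The best previous bound is
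\[1-\delta_{\Kq}=\Omega_{r,\eps}(q^{1-r-\eps})\qquad\text{for every }\eps>0.\]
It combines a fractional result of Delcourt, Lesgourgues and Postle~\cite{DLP} with a reduction due to Henderson and Postle~\cite{HP}.

We prove a bound which matches \eqref{eq:lower} and applies to every $F$. The \emph{strong chromatic number} $\chi(F)$ is the least number of colours in a vertex colouring of $F$ in which no edge repeats a colour. Thus $r\le\chi(F)\le|V(F)|$.

\begin{theorem}[$F$-designs in hypergraphs of large minimum degree]\label{thm:mindeg}
For every $r\ge3$ there is $c_r>0$ with the following property. Let $F$ be an $r$-graph on $f>r$ vertices, none isolated, and let $\chi:=\chi(F)$. There are $n_0$ and $\gamma>0$ such that for all $n\ge n_0$ and $1\le\lambda\le\gamma n^{f-r}$, every $(F,\lambda)$-divisible $r$-graph $G$ on $n$ vertices with
\[\delta(G)\ge\Big(1-c_r\frac{\log\chi}{\chi^{r-1}}\Big)n\]
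has an $(F,\lambda)$-design.
\end{theorem}

An edge lies in $O(n^{f-r})$ copies of $F$, so the range of $\lambda$ has the largest possible order. For cliques we obtain the order of three thresholds. Recall that a \emph{$\Kq$-factor} is a partition of the vertex set into copies of $\Kq$.

\begin{cor}\label{cor:order}
Let $r\ge3$. Then $\delta_{\Kq}$, $\delta^*_{\Kq}$ and the minimum degree threshold for $\Kq$-factors (when $q\mid n$) are all of the form $1-\Theta_r(\log q/q^{r-1})$.
\end{cor}

So the conjectured degree condition is sufficient, but it is not of the optimal order. In particular, the logarithm in \eqref{eq:lower} cannot be removed, contrary to what was expected in~\cite{HP}. The statement on factors answers a question of Lo and Markstr\"om~\cite[Question~1.7]{LM}. The best previous bound for factors, due to Delcourt, Henderson, Lesgourgues and Postle~\cite{DHLP}, has $(\log q)^{1-1/(r-1)}$ in place of $\log q$.

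We do not determine the implied constants, and we do not decide whether $\delta_{\Kq}=\delta^*_{\Kq}$. Also, Theorem~\ref{thm:mindeg} has the optimal order as a function of $\chi$, but it need not be tight for each individual $F$.

\subsection{$F$-designs in quasirandom hypergraphs}
An $r$-graph $G$ on $n$ vertices is \emph{$(c,h,p)$-typical} if $|\bigcap_{S\in A}G(S)|=(1\pm c)p^{|A|}n$ for every set $A$ of at most $h$ sets of size $r-1$. Theorem~1.1 of~\cite{GKLO} finds $(F,\lambda)$-designs in typical hosts for $\lambda\le\gamma n$. It needs $h=2^r\binom{q+r}{r}$ and $c\le0.9(p/2)^h/(q^r4^q)$, where $q=2f\cdot f!$. Our method improves all three parameters.

\begin{theorem}[$F$-designs in typical hypergraphs]\label{thm:typical}
Let $r\ge2$ and $p\in(0,1]$. Let $F$ be an $r$-graph on $f>r$ vertices, none isolated, and put
\[h:=(4r\chi(F))^{r-1},\qquad c:=(4r\chi(F))^{-r-2}.\]
There are $n_0$ and $\gamma>0$ such that for all $n\ge n_0$ and $1\le\lambda\le\gamma n^{f-r}$, every $(c,h,p)$-typical $(F,\lambda)$-divisible $r$-graph on $n$ vertices has an $(F,\lambda)$-design.
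\end{theorem}

Keevash's theorem for general $F$~\cite{Ke2} allows $p$ to tend to zero, which ours does not, but it requires $c$ to be small in terms of $p$.

\subsection{Outline of the paper}
In Section~\ref{sec:robust} we state the two results on which everything rests. The first gives fractional clique decompositions at the optimal degree. The second turns these into $F$-designs. Section~\ref{sec:tools} collects tools.

The fractional result is proved in Section~\ref{sec:frac}. We need a large random independent set in the complement of $G$ which contains all edges of $G$ with almost exactly the same probability. As in~\cite{DLP,KMV}, we first pass to a random sample of the vertices, on which the complement is locally tree-like. We then run a nibble in the spirit of~\cite{AKPSS}, which is the source of the logarithm. The main new point is a choice of update rule for which all correlations along trees cancel. We control the remaining correlations by comparison with processes that see only a few edges. This is related to the local distributions of~\cite{BGMT}, and our truncation at geometrically growing orders resembles the pruning in~\cite{BGS}.

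Sections~\ref{sec:approx}--\ref{sec:div} provide approximate decompositions, absorbers and a way to adjust divisibility. At our minimum degree, a given clique on $\chi$ vertices may have no common neighbour. We therefore build absorbers in steps, each of which is attached to at most $4r$ earlier vertices. In Section~\ref{sec:main} we combine these parts using the refined absorption method of Delcourt and Postle~\cite{DP}.

\section{Notation}

Hierarchies such as $1/n\ll\gamma\ll\xi$ are read from right to left. Logarithms are natural. We write $K_q$ for $\Kq$. For a set $B$ of $r$-sets, $V(B)$ is their union, and a \emph{leaf} of $B$ is a vertex lying in exactly one of them. Given a weighting of cliques, the \emph{load} of an edge is the total weight of the cliques containing it. The \emph{blow-up} $F^{\times t}$ arises from $F$ by replacing each vertex with a class of $t$ vertices and each edge with a complete $r$-partite $r$-graph.

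An \emph{$r$-vector} is an integer combination of $r$-sets, and we identify an $r$-graph with the sum of its edges. The \emph{degree} of a set $S$ in an $r$-vector $J$ is the sum of the entries of $J$ on the $r$-sets containing $S$. For $|S|=i$ we call it an \emph{$i$-degree}. Divisibility is defined for vectors as for graphs. We call $J$ \emph{$t$-null} if all its $i$-degrees with $i<r$ are divisible by $t$.

We regard sets as monomials, so that vectors on disjoint vertex sets can be multiplied. A \emph{$k$-octahedron} is a product $\omega=(u_1^0-u_1^1)\cdots(u_k^0-u_k^1)$ on $2k$ distinct vertices, where the empty product is~$1$. Let $T=\{a_1,\dots,a_k\}$ be a subset of an edge of $F$, and let $\psi$ be an injection from $V(F)\sm T$ whose image avoids $V(\omega)$. For $c\in\{0,1\}^k$, let $F_c$ be the copy of $F$ obtained by extending $\psi$ with $a_i\mapsto u_i^{c_i}$. Then
\begin{equation}\label{eq:oct}
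\omega\cdot\psi(F(T))=\sum_{c\in\{0,1\}^k}(-1)^{c_1+\dots+c_k}F_c,
\end{equation}
because the images of the edges not containing $T$ cancel. For $k=r$ the left side is $\omega$.

\section{Decompositions of robust hypergraphs}\label{sec:robust}

\begin{theorem}[Fractional decomposition theorem]\label{thm:frac}
For every $r\ge3$ there is $c>0$ such that for every $q>r$ there are $C$ and $n_0$ with the following property. Every $r$-graph $G$ on $n\ge n_0$ vertices with $\delta(G)\ge(1-c\log q/q^{r-1})n$ has a fractional $K_q$-decomposition with all weights at most $Cn^{r-q}$.
\end{theorem}

\begin{defin}
An $r$-graph $G$ on $n$ vertices is \emph{$(\xi,q)$-robust} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item For every set $Z$ of at most $4r$ vertices, there are at least $\xi n^q$ sets $Q\In V(G)\sm Z$ of size $q$ such that every $r$-subset of $Z\cup Q$ which meets $Q$ is an edge of $G$.
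\item For every $Y\In G$ with $\Delta(Y)\le\xi n$, the $r$-graph $G-Y$ has a fractional $K_{2q}$-decomposition with all weights at most $n^{r-2q}/\xi$.
\end{enumerate}
\end{defin}

Conditions of this kind also appear in~\cite{GKLO,Ke,Ke2}. What matters here is that $|Z|$ is bounded in terms of $r$ alone, and that $q$ need only be linear in $\chi(F)$.

\begin{theorem}[Designs in robust hypergraphs]\label{thm:robust}
Let $1/n\ll\gamma\ll\xi,1/f,1/q$ and $f>r\ge2$. Let $F$ be an $r$-graph on $f$ vertices, none isolated, with $q\ge\max\{\chi(F),2r\}$, and let $1\le\lambda\le\gamma n^{f-r}$. Then every $(\xi,q)$-robust $(F,\lambda)$-divisible $r$-graph on $n$ vertices has an $(F,\lambda)$-design.
\end{theorem}

\section{Tools}\label{sec:tools}

\subsection{Known results}
The first tool removes small errors from a fractional decomposition.

\begin{lemma}\label{lem:fix}
Let $q>r\ge2$ and $\eta:=\binom{rq}{r}^{-1}$. Let $G$ be an $r$-graph on $n$ vertices. Suppose that its copies of $K_{rq}$ have weights in $[0,Cn^{r-rq}]$ and that all loads lie in $[1-\eta,1]$. Then $G$ has a fractional $K_q$-decomposition with all weights at most $2Cn^{r-q}$.
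\end{lemma}

\begin{proof}
By~\cite[Corollary~2.5]{DLP}, every function $K_{rq}\to[1-\eta,1]$ is the load function of a non-negative weighting of the copies of $K_q$ in $K_{rq}$. Apply this in each $K_{rq}$ of $G$ to the function $e\mapsto(1-\eta)/\mathrm{load}(e)$. Multiply the result by the weight of that $K_{rq}$, add up, and divide by $1-\eta$. The weight bound holds as a $K_q$ lies in at most $n^{rq-q}$ copies of $K_{rq}$.
\end{proof}

\begin{theorem}[{Ehard, Glock and Joos~\cite[Theorem~1.2]{EGJ}}]\label{thm:EGJ}
Let $\delta\in(0,1)$, $k\ge2$ and $\eps:=\delta/50k^2$, and let $D$ be sufficiently large. Let $\mathcal H$ be a $k$-graph with at most $\exp(D^{\eps^2})$ edges, in which each vertex lies in at most $D$ edges and each pair in at most $D^{1-\delta}$. Suppose we are given at most $\exp(D^{\eps^2})$ functions $w\colon\mathcal H\to\mathbb R_{\ge0}$, each with $w(\mathcal H)\ge D^{1+\delta}\max w$. Then $\mathcal H$ has a matching $\mathcal M$ with $w(\mathcal M)=(1\pm D^{-\eps})w(\mathcal H)/D$ for each of them.
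\end{theorem}

\begin{theorem}[{Delcourt and Postle~\cite[Theorem~1.7]{DP}}]\label{thm:DP}
For all $q>r$ there is $C$ such that the following holds for $0<\rho\le1/C$ and sufficiently large $n$. Let $X\In K_n$ with $\Delta(X)\le\rho n$. Then there are $A\In K_n-X$ with $\Delta(A)\le C\rho n$ and a family $\cK$ of copies of $K_q$ in $X\cup A$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item every edge lies in at most $C$ members of $\cK$;
\item for every $K_q$-divisible $L\In X$, some subfamily $\cK(L)\In\cK$ decomposes $A\cup L$.
\end{enumerate}
\end{theorem}

The next result is the balancer lemma \cite[Lemma~9.9]{GKLO} with all moduli equal to $t$, in our notation. The case $k=0$ is trivial.

\begin{lemma}[\cite{GKLO}]\label{lem:balancer}
Let $0\le k<r$ and $h\mid t$. Let $J$ be an $r$-vector on at least $2r$ vertices whose $i$-degrees are divisible by $t$ for all $i<k$ and whose $k$-degrees are divisible by $h$. Then there are $k$-octahedra $\omega_1,\dots,\omega_m$ such that each $k$-set $S$ has a non-zero entry in at most $2^k(k!)^2t$ of them, and the degree of $S$ in $J$ is congruent to $h\sum_i\omega_i(S)$ modulo $t$.
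\end{lemma}

\begin{fact}[\cite{GKLO}]\label{fact:integral}
Let $F$ be an $r$-graph on more than $r$ vertices. Then $K_n$ is $F$-divisible for infinitely many $n$. After adding isolated vertices, every $F$-divisible $r$-graph $L$ is an integer combination of copies of $F$.
\end{fact}

\begin{proof}
The first statement is \cite[Proposition~4.1]{GKLO}. For large such $n$, both $K_n$ and $K_n-L$ have $F$-decompositions by the case $p=1$ of \cite[Theorem~1.1]{GKLO}. Subtract one from the other.
\end{proof}

Call $t$ \emph{admissible} for $F$ if it is divisible by every $Deg(F)_i$ and is a product of prime powers which are all at least $f:=|V(F)|$. Every positive integer has an admissible multiple.

\begin{fact}\label{fact:blocks}
If $t$ is admissible for $F$, then $F^{\times t}$ is $t$-null and has an $F$-decomposition into copies which map each vertex of $F$ to its own class. One such copy may be prescribed.
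\end{fact}

\begin{proof}
An $i$-degree of $F^{\times t}$ is a multiple of $t^{r-i}$. Identify each class with a product of finite fields of order at least $f$. This ring has elements $\alpha_v$, $v\in V(F)$, with invertible differences. Each polynomial $P$ of degree less than $r$ gives the copy $v\mapsto(v,P(\alpha_v))$, and by interpolation these copies form a decomposition. We may label the classes so that $P=0$ gives the prescribed copy.
\end{proof}

We call the copies in this decomposition the \emph{blocks} of $F^{\times t}$.

\subsection{Rooted embeddings}

\begin{defin}
Fix $q$. In a \emph{light step} we choose a set $Z$ of at most $4r$ existing vertices, add a set $W$ of new vertices, and add some edges inside $Z\cup W$ which all meet $W$. We require that $W$ can be $q$-coloured so that no added edge contains two vertices of $W$ of the same colour. A \emph{light extension} of a set $R$ is an $r$-graph built by light steps from the edgeless $r$-graph on $R$.
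\end{defin}

\begin{lemma}\label{lem:light}
Let $A$ be a light extension of $R$ with $a$ new vertices, and let $1/n\ll\xi'\ll\xi,1/q,1/|V(A)|$. If $G$ has $n$ vertices and satisfies {\rm(R1)}, then every injection $R\to V(G)$ extends to at least $\xi'n^a$ embeddings of $A$ in $G$.
\end{lemma}

\begin{proof}
It suffices to consider one step. Let $\mathcal A\In V(G)^q$ consist of the orderings of the sets $Q$ given by (R1) for the image of $Z$, and let $s:=|W|$. By $q$ applications of H\"older's inequality, at least $\xi^{s^q}n^{qs}$ arrays $(x_{i,j})_{i\le q,j\le s}$ have all their transversals in $\mathcal A$. Only $O(n^{qs-1})$ of these repeat a vertex or use an earlier one. Each of the others yields an embedding, in which colour $i$ is mapped into row $i$.
\end{proof}

A \emph{complex} is a family of sets which is closed under taking subsets. For a complex $\cZ$ and a set $W$, let $\cZ*W:=\{T\cup W':T\in\cZ,\ W'\In W\}$. A list of complexes on $n$ vertices is \emph{$\rho$-bounded} if every set $T$ with $|T|<r$ belongs to at most $\rho n^{r-|T|}$ of them.

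\begin{lemma}\label{lem:greedy}
For all $r,s$ and $\xi>0$ there is $C$ such that the following holds for $0<\rho\le1/C$ and sufficiently large $n$. Let $Y$ be an $r$-graph on $[n]$ with $\Delta(Y)\le\rho n$. Let $\cZ_1,\dots,\cZ_m$ be a $\rho$-bounded list of complexes on $[n]$, each consisting of at most $s$ sets of size less than $r$. For each $i$, let $\cW_i$ be a set of at least $\xi n^{a_i}$ sequences of $a_i\le s$ distinct vertices outside $\bigcup\cZ_i$. Then we can choose $W_i\in\cW_i$ such that the following hold, where $E_i$ is the set of $r$-sets in $\cZ_i*W_i$:
\begin{enumerate}[label=\rm(\roman*)]
\item $Y,E_1,\dots,E_m$ are pairwise disjoint and $\Delta(\bigcup_iE_i)\le C\rho n$;
\item the list of all $\cZ_i*W_i$ is $C\rho$-bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $C_0:=2^{r+2}s^r/\xi$. Choose the $W_i$ in turn, each uniformly among the sequences for which $E_i$ avoids $Y_i:=Y\cup\bigcup_{j<i}E_j$. Stop if the complexes $\cZ_j*W_j$ obtained so far are no longer $C_0\rho$-bounded. Until then $\Delta(Y_i)\le(1+2sC_0)\rho n$. Every member of $E_i$ contains a vertex of $W_i$, so for large $C$ at least half of $\cW_i$ is available. Hence for $|T|<r$, whatever the history,
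\[\pr(T\in\cZ_i*W_i)\le\sum_{T'\In T,\;T'\in\cZ_i}2s^r\xi^{-1}n^{-|T\sm T'|}.\]
The sum of these bounds over $i$ is at most $C_0\rho n^{r-|T|}/2$. By Chernoff's inequality and a union bound over $T$, with high probability the list remains $C_0\rho$-bounded to the end.
\end{proof}

\section{Fractional decompositions}\label{sec:frac}

In this section we prove Theorem~\ref{thm:frac}. Throughout, $r\ge3$ and $1/N\ll\eps\ll\beta\ll1/r$, and we put
\[p:=N^{-\eps},\qquad\theta:=\frac{1}{100r2^r},\qquad\ell:=\Big\lfloor\frac{\eps\log N}{4\log(20r)}\Big\rfloor.\]

\subsection{Forests}
A set $B$ of $r$-sets is a \emph{forest} if it can be ordered so that each member meets the union of the earlier ones in at most one vertex. A non-empty forest has $|V(B)|>(r-1)|B|$. Counting incidences shows that for any $B$,
\begin{equation}\label{eq:leaves}
B\text{ has at least }2|V(B)|-r|B|\text{ leaves.}
\end{equation}
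So a forest with at least two edges has at least $2r-2>r$ leaves. This allows us to destroy all edges of a forest without creating correlations. The case of a matching was used in~\cite{DLP}.

\begin{lemma}\label{lem:forest}
Let $B$ be a forest with $V(B)\In X$. There is a random set $X'\In X$ which contains no edge of $B$, such that $\pr(e\In X')=2^{-r}$ for all $e\in\binom Xr\sm B$ and $\pr(|X'|<|X|/8)\le\eul^{-|X|/16}$.
\end{lemma}

\begin{proof}
Consider the equations $\sum_{v\in e'}b_v=1$, $e'\in B$, over $\mathbb F_2$. The sum of two or more left sides involves more than $r$ variables. So the system is solvable, and if $e\in\binom Xr\sm B$, then no non-empty sum of left sides is supported in $e$. In a uniformly random solution, $(b_v)_{v\in e}$ is therefore uniform. Let $X':=\{v:b_v=0\}$. As $|B|\le|X|/2$, at least $|X|/2$ of the variables are independent and uniform, and Hoeffding's inequality gives the last assertion.
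\end{proof}

\subsection{Random independent sets}
Call an $r$-graph $H$ \emph{sparse} if
\begin{enumerate}[label=(S\arabic*)]
\item every set of at most $2r$ edges of $H$ is a forest (so $H$ is linear), and
\item $|V(B)|\ge(r-5/4)|B|$ for all $B\In H$ with $|B|\le N^\beta$.
\end{enumerate}
Suppose that $V(H)$ is partitioned into \emph{layers} $V_1,\dots,V_\ell$ and that every edge meets each layer at most once. The \emph{top} of an edge $e$ is its vertex in the latest layer. Its \emph{base} $e^-$ consists of the other vertices, and its \emph{level} is the largest $j$ with $e^-\cap V_j\ne\emptyset$. Let $L_j(v)$ be the set of edges with top $v$ and level $j$, and let $V_{\le j}:=V_1\cup\dots\cup V_j$.

\begin{lemma}\label{lem:nibble}
Let $H$ be a sparse $r$-graph on $N$ vertices, each of which lies in at most $N^{r\eps}$ edges. Suppose that $H$ has layers as above, and that $|L_j(v)|\le\theta(5p)^{1-r}$ for all $j$ and $v$. Then there is a random independent set $X$ of $H$ such that
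\begin{enumerate}[label=\rm(\roman*)]
\item $\pr(W\In X)\le(3p)^{|W|}$ whenever $|W|\le\log^3N$;
\item $\pr(e\In X)=(1\pm\eul^{-\log^3N})p^r$ for every $r$-set $e\notin H$;
\item $\pr(|X|<pN/2)\le N^{-r-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_j:=(20r)^{\ell-j}\lceil\log^3N\rceil$. Then $k_0\le p^{-1/3}$ and $2^\ell p\le1$. Put $p':=p/(1-p)$. For variables indexed by vertices or edges, a set as a subscript denotes the product over that set.

\step{Step 1: The process.}
Let $y_v^0:=p$ for all $v$. In round $j\in[\ell]$, we put each $v\in V_j$ into $X$ independently with probability $y_v^{j-1}$. Write $x_v$ for the indicator of $v\in X$, and let
\[\zeta_v:=\frac{x_v-p}{1-p}\in\{1,-p'\},\qquad z_e:=\prod_{u\in e^-}\zeta_u\in[-p',1].\]
We finish the round by setting
\[y_v^j:=\begin{cases}x_v&\text{if }v\in V_{\le j},\\ y_v^{j-1}\min\big\{2,\prod_{e\in L_j(v)}(1-z_e)\big\}&\text{otherwise.}\end{cases}\]
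All these values lie in $[0,1]$. If $e^-\In X$, then $z_e=1$ and the top of $e$ is not chosen. So $X$ is independent.

\step{Step 2: Local processes.}
For $B\In H$ with $|B|\le p^{-1/2}$, let $\E_B$ denote expectation in the same process run with $B$ in place of $H$. As $(1+p')^{|B|}\le2$, the truncation at $2$ has no effect in that process, and $y_v^j\le2p$ for all $v\notin V_{\le j}$. Hence $\E_By_W^j\le(2p)^{|W|}$ for every set $W$.

Let $|W|\le k_0$. Call $B\In H$ \emph{$W$-closed} if $|B|\le N^\beta$ and all leaves of $B$ lie in $W$. By \eqref{eq:leaves} and (S2), such a $B$ has at least $(r-5/2)|B|\ge|B|/2$ leaves, so $|B|\le2|W|$. It follows that the union of two $W$-closed sets is $W$-closed. So there is a unique maximal $W$-closed set $\cl W$. We have $|\cl W|\le2|W|$, and $\cl U\In\cl W$ for $U\In W$. Define
\[\mu_j(W):=\E_{\cl W}\,y_W^j.\]

\begin{claim}\label{cl:local}
If $|B|\le p^{-1/2}$ and $|W|\le k_0$, then $\E_By_W^j=\E_{B\cap\cl W}\,y_W^j$.
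\end{claim}

Suppose that $B\not\In\cl W$. Then $B\cup\cl W$ has a leaf $u\notin W$, and the edge $e$ containing $u$ lies in $B\sm\cl W$. We show that deleting $e$ from $B$ does not change the expectation. The claim then follows by induction.

If $u$ is the top of $e$, then $e$ affects only $u$, and $u$ affects no other vertex. If $u\in e^-$, then $u$ is chosen with probability exactly $p$, independently of the past. It affects the other vertices only through the factor $1-z_e$ in the value $y_v$ of the top $v$ of $e$. Both the conditional law of $x_v$ and, until $v$ is decided, the product $y_W^j$ are affine in this factor. As $\E\zeta_u=0$, averaging over $x_u$ replaces the factor by~$1$. This proves Claim~\ref{cl:local}.

\step{Step 3: Comparison with the local processes.}

\begin{claim}\label{cl:compare}
For $0\le j\le\ell$ and $|W|\le k_j$, we have $|\E y_W^j-\mu_j(W)|\le p^{|W|}\eul^{-k_j}$. In particular, $\E y_W^j\le(3p)^{|W|}$.
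\end{claim}

We use induction on $j$, the case $j=0$ being trivial. Let $j\ge1$, $k:=k_j$ and $d:=20k$. Note that $k+(r-1)d\le k_{j-1}$. Put $L:=\bigcup_{v\in W}L_j(v)$, so that $|L|\le N^\beta$. For a set $U$, let
\[Y_U:=\prod_{v\in U\cap V_{\le j}}x_v\prod_{v\in U\sm V_{\le j}}y_v^{j-1}.\]
Then $Y_U$ and $y_U^{j-1}$ have the same expectation, both in the true process and in every local one. We have $y_W^j=Y_W\Phi$, and we will approximate $\Phi$ by $P$, where
\[\Phi:=\prod_{v\in W}\min\Big\{2,\prod_{e\in L_j(v)}(1-z_e)\Big\},\qquad P:=\sum_{I\In L,\;|I|<d}(-1)^{|I|}z_I.\]

Let $L''$ consist of the edges in $L$ whose base meets $W$ or the base of another edge in $L$, and let $L':=L\sm L''$. Share each vertex of $V(L'')\sm W$ equally among the edges of $L''$ containing it. Each edge receives at most $r-3/2$, so $|V(L'')|\le k+(r-3/2)|L''|$. By (S2),
\begin{equation}\label{eq:overlap}
|L''|\le4k.
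\end{equation}
The bases of the edges in $L'$ are disjoint from each other and from $W$, and $|L'|(5p)^{r-1}\le\theta k$.

\step{Step 3.1: The main term.}
Fix $I\In L$ with $|I|<d$, and write $V(I)$ for the union of its edges. For $a\ge1$ we have $\zeta_u^a=\sigma+(1-\sigma)x_u$, where $\sigma=(-p')^a$ satisfies $|\sigma|+|1-\sigma|p\le3p$. Also $Y_W\zeta_u=Y_W$ for $u\in W\cap V_{\le j}$. So there are constants $c_U$ with
\[Y_Wz_I=\sum_{W\In U\In W\cup V(I)}c_UY_U,\qquad\sum_U|c_U|p^{|U|}\le p^{|W|}(3p)^{(r-1)|I\cap L'|}.\]
Let $B_I:=\cl{W\cup V(I)}\sm L$. Edges of level $j$ do not affect the values $y^{j-1}_v$, so Claim~\ref{cl:local} gives $\E_{B_I}Y_U=\mu_{j-1}(U)$ for all these $U$. By the induction hypothesis and \eqref{eq:overlap},
\begin{equation}\label{eq:main}
\sum_{|I|<d}\big|\E[Y_Wz_I]-\E_{B_I}[Y_Wz_I]\big|\le p^{|W|}\eul^{-k_{j-1}}2^{4k}\eul^{\theta k}\le\tfrac12p^{|W|}\eul^{-k}.
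\end{equation}

Let $L_0:=L\cap\cl W$, and for $I'\In L_0$ let $\nu(I'):=\E_{(\cl W\sm L)\cup I'}\,y_W^j$. For $I'\In I$, the expectation of $Y_W\prod_{e\in I'}(1-z_e)$ under $\E_{B_I}$ equals $\E_{B_I\cup I'}\,y_W^j$. By Claim~\ref{cl:local} this is $\nu(I'\cap L_0)$. Hence
\[\E_{B_I}[Y_Wz_I]=\sum_{I'\In I}(-1)^{|I'|}\nu(I'\cap L_0),\]
which vanishes unless $I\In L_0$. Since $|L_0|\le2k<d$, M\"obius inversion yields
\[\sum_{|I|<d}(-1)^{|I|}\E_{B_I}[Y_Wz_I]=\nu(L_0)=\mu_j(W).\]
Together with \eqref{eq:main}, this shows that $|\E[Y_WP]-\mu_j(W)|\le\frac12p^{|W|}\eul^{-k}$.

\step{Step 3.2: The remainder.}
Put
\[s:=\sum_{e\in L}|z_e|,\qquad\tau_e:=p'\sum_{u\in e^-}\prod_{u'\in e^-\sm\{u\}}|\zeta_{u'}|,\qquad s_v:=\sum_{e\in L_j(v)}\tau_e.\]
Note that $-z_e\le\tau_e\le2rp$. We first check the pointwise bound
\begin{equation}\label{eq:pointwise}
|\Phi-P|\le2(\eul s/d)^d+\sum_{v\in W}(2\eul s_v)^d.
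\end{equation}
If $s>d$, then $|P|\le\sum_{i<d}s^i/i!\le(\eul s/d)^d$ and $0\le\Phi\le2^k\le(\eul s/d)^d$. Now let $s\le d$ and $\Pi:=\prod_{e\in L}(1-z_e)$. Then $|\Pi-P|\le\sum_{i\ge d}s^i/i!\le(\eul s/d)^d$ and $0\le\Phi\le\Pi\le\eul^d$. If $\Phi\ne\Pi$, then the truncation at $2$ applies to some $v\in W$. In this case $s_v>\log2>1/2$, so $\Pi-\Phi\le(2\eul s_v)^d$. This proves \eqref{eq:pointwise}.

As $|\zeta_u|=p'+(1-p')x_u$, the right side of \eqref{eq:pointwise} is a polynomial $R$ in the $x_u$, $u\in V_{\le j}$, with non-negative coefficients and degree at most $(r-1)d$. Let $\E^*$ denote expectation when $x_u=1$ for $u\in W$ and the other $x_u$ are independent Bernoulli variables with mean $3p$. Applying the induction hypothesis to each monomial gives
\[\E[Y_WR]\le(3p)^{|W|}\,\E^*R.\]

For $u\notin W$ we have $\E^*|\zeta_u|\le5p$. So under $\E^*$, the variable $s$ is at most $4k$ plus a sum of independent $[0,1]$-valued variables with total mean at most $\theta k$. Hence
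\[\E^*(\eul s/d)^d\le\eul^{-d}\,\E^*\exp(\eul s)\le\exp(-d+4\eul k+\theta k\eul^{\eul})\le\eul^{-8k}.\]
Since $H$ is linear, the summands $\tau_e$ of $s_v$ are independent under $\E^*$. At most $k$ of the corresponding bases meet $W$, so $\E^*s_v\le r\theta+2rpk$. When we expand $s_v^d$, each factor is either a new summand or repeats one of at most $d$ earlier ones. Therefore
\[\E^*s_v^d\le(r\theta+2rpk+2rpd)^d\le(2r\theta)^d.\]
As $4\eul r\theta\le\eul^{-2}$, we conclude that
\[\E[Y_W|\Phi-P|]\le(3p)^{|W|}(2\eul^{-8k}+k\eul^{-2d})\le\tfrac12p^{|W|}\eul^{-k}.\]
Together with Step~3.1, this proves Claim~\ref{cl:compare}.

\step{Step 4: Conclusion.}
The variable $y_W^\ell$ is the indicator of $W\In X$, so Claim~\ref{cl:compare} gives (i). It also shows that $\pr(W\In X)=(1\pm\eul^{-k_\ell})p^{|W|}$ if $|W|\le k_\ell$ and $\cl W=\emptyset$. For an $r$-set $e$, the set $\cl e$ has at most $2r$ edges, so it is a forest by (S1). All its leaves lie in $e$, so $\cl e\In\{e\}$. This gives (ii).

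For (iii), let $k:=4(r+4)$. Suppose that $|U|\le k$ and that the vertices of $U$ have pairwise distance more than $2k$ in $H$. A component of $\cl U$ would contain at most one vertex of $U$, and hence at most one leaf. It would then have at most two edges, contradicting (S1). So $\cl U=\emptyset$.

By the degree bound, we can greedily split $V(H)$ into at most $N^{1/10}$ classes within which all distances exceed $2k$. For each class $V'$, the $k$th moment of $|X\cap V'|-p|V'|$ differs from that of a centred binomial variable by at most $(2N)^k\eul^{-k_\ell}$. So it is $O(N^{k/2})$, and $\big||X\cap V'|-p|V'|\big|\le N^{3/4}$ fails with probability $O(N^{-r-4})$. A union bound over the classes proves (iii).
\end{proof}

\subsection{Sampling}
A random sample of a hypergraph of small maximum degree need not be sparse. For instance, it may contain two vertices with the same link. However, the edges that cause trouble can be split into a bounded number of forests.

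\begin{lemma}\label{lem:sample}
There are $m$ and $C$, depending only on $r$, such that the following holds when $n$ is sufficiently large in terms of $N$. Let $N^\eps\le\alpha N^{r-1}\le N^{r\eps}/2$, and let $H$ be an $r$-graph on $n$ vertices with $\Delta(H)\le\alpha n$. Call an $N$-set $S\In V(H)$ \emph{good} if
\begin{enumerate}[label=\rm(G\arabic*)]
\item each vertex lies in at most $C\alpha N^{r-1}$ edges of $H[S]$;
\item every set of at most $N^\beta$ edges of $H[S]$ is a union of $m$ forests;
\item $H[S]-H_0$ is sparse for some $H_0\In H[S]$ with $|H_0|\le N^\beta$.
\end{enumerate}
Then for every $r$-set $e_0$, a uniformly random $N$-set containing $e_0$ is good with probability at least $1-N^{-r-1}$.
\end{lemma}

\begin{proof}
Choose $S$ as a random sequence of distinct vertices starting with $e_0$, and identify it with $[N]$. Call a set $B$ of $r$-sets \emph{peelable} if it can be ordered so that each member has a vertex lying in no earlier member. Expose the members in this order, each with that vertex last. This shows that $\pr(B\In H)\le(2\alpha)^{|B|-r}$, and that $\pr(B\In H)\le(2\alpha)^{|B|}$ if none of these vertices lies in $e_0$.

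Let $\Lambda:=3r^2$. For $b\le N^{2\beta}$ and $a\le rb$, the expected number of peelable sets of $b$ edges on $a$ vertices is at most $N^aa^{rb}(2\alpha)^{b-r}\le N^{a-(r-9/8)b+r^2}$. So with probability at least $1-N^{-r-2}$,
\begin{equation}\label{eq:peel}
|V(B)|\ge(r-9/8)|B|-\Lambda\quad\text{for all peelable }B\In H[S]\text{ with }|B|\le N^{2\beta}.
\end{equation}
Assume from now on that \eqref{eq:peel} holds. Below, $C_1,C_2,C_3$ depend only on $r$.

For $Z\In S$, let $\bar Z$ be the smallest superset of $Z$ such that every edge of $H[S]$ with two vertices in $\bar Z$ lies inside $\bar Z$. We can obtain $\bar Z$ by adding offending edges one at a time. The first $b$ of these form a peelable set on at most $|Z|+(r-2)b$ vertices. If $|Z|\le N^{2\beta}/3$, then \eqref{eq:peel} gives $b\le2(|Z|+\Lambda)$, and so
\begin{equation}\label{eq:closure}
|\bar Z|\le2r(|Z|+\Lambda).
\end{equation}
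In particular, each pair of vertices lies in at most $C_1$ edges of $H[S]$.

Next, every set $Z$ with $|Z|\le N^{2\beta}/3$ spans at most $C_2|Z|$ edges. Otherwise, some non-empty $Z'\In Z$ has the property that each $v\in Z'$ lies in more than $C_2$ edges inside $Z'$. At least $C_2/(rC_1)$ of these pairwise meet only in $v$. Let $Z_0$ contain each vertex of $Z'$ independently with probability $1/(8r)$. As $r-1\ge2$, for large $C_2$ each $v\in Z'$ lies in $\bar Z_0$ with probability at least $1/2$. Taking expectations in \eqref{eq:closure} gives $|Z'|/2\le|Z'|/4+2r\Lambda$. This is impossible if $C_2>(8r\Lambda)^r$.

Applying this bound to $\bar Z$, we see that if $|Z|\le rN^\beta$, then at most $C_3|Z|$ edges have two or more vertices in $Z$.

\step{Proof of {\rm(G2)}.}
Let $|B|\le N^\beta$. We order $V(B)$ from last to first. If $Z$ is the set of remaining vertices, we place last a vertex of $Z$ that lies in at most $rC_3$ of the edges with two or more vertices in $Z$. Then each vertex is a non-first vertex of at most $rC_3$ edges of $B$. So we can greedily colour $B$ with $m:=\lceil r^2C_3\rceil$ colours so that no vertex is a non-first vertex of two edges of the same colour. Ordering each colour class by first vertices shows that it is a forest.

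\step{Proof of {\rm(G1)}.}
Let $s:=\lceil6\alpha N^{r-1}\rceil$ and $v\in S$. Consider sets of $s$ edges through $v$ which are otherwise disjoint from each other and from $e_0$. One exists with probability at most $(2\alpha N^{r-1})^s/s!\le(\eul/3)^s$. If none exists, then $v$ lies in at most $C_1(rs+r)$ edges.

\step{Proof of {\rm(G3)}.}
Let $g:=8(\Lambda+r)$. A \emph{cycle} is a minimal set of edges which is not a forest. It is either a pair of edges sharing two or more vertices, or a loose cycle. So a cycle with $b$ edges is peelable and has at most $(r-1)b$ vertices. The sum of our probability bounds over all potential cycles which avoid $e_0$ and have at most $g$ edges is therefore at most $M:=N^{2rg\eps}$. With $s:=\lceil3M\rceil$, the probability of having $s$ vertex-disjoint such cycles is at most $M^s/s!\le(\eul/3)^s$.

Outside this event, there is a set $R\supseteq e_0$ of at most $rgs+r$ vertices which meets all cycles with at most $g$ edges. Let $H_0$ consist of the edges meeting $R$. By (G1), $|H_0|\le N^\beta$. Any $g$ or fewer edges of $H[S]-H_0$ form a forest, so (S1) holds.

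Suppose that $B\In H[S]-H_0$ is a minimal counterexample to (S2). By \eqref{eq:leaves}, every non-empty proper subset of $B$ has a leaf, so $B$ minus an edge is peelable. Now \eqref{eq:peel} gives $(r-9/8)(|B|-1)-\Lambda<(r-5/4)|B|$. Hence $|B|\le g$ and $B$ is a forest, a contradiction.

The probabilities of the exceptional events sum to less than $N^{-r-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:frac}}
Let $m$ and $C$ be as in Lemma~\ref{lem:sample}. Fix $\beta$, $\eps$ and then a sufficiently small $c_1>0$, all depending only on $r$. Let $N$ be the least integer which exceeds a large constant depending on $r$ and satisfies $8^{-2m}pN/2\ge rq$. Put
\[\alpha:=c_1\frac{\log N}{(pN)^{r-1}}.\]
Since $pN=O_r(q)$ and $N\ge q$, we have $\alpha\ge c\log q/q^{r-1}$ for some $c=c(r)>0$. Let $G$ be as in the theorem, and let $H$ be its complement. Then $\Delta(H)\le\alpha n$.

Fix a good set $S$ and a set $H_0$ as in (G3). Put $D:=C\alpha N^{r-1}$ and $D':=2r^2D/\ell$. By the choice of $c_1$, we have $D'\le\theta(5p)^{1-r}$. Assign the vertices of $S$ to $\ell$ layers independently and uniformly. Let $H_1$ consist of the edges of $H[S]-H_0$ whose vertices lie in distinct layers, and let $H_2$ consist of its other edges. Since $H[S]-H_0$ is linear, Chernoff's inequality shows that we can fix an assignment in which, for all $v$ and $j$, we have $|L_j(v)|\le D'$ in $H_1$, and $v$ lies in at most $D'$ edges of $H_2$. Let $X$ be the random independent set of $H_1$ given by Lemma~\ref{lem:nibble}.

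We show that the components of $H_2[X]$ are small. Let $b:=\lceil\log^2N\rceil$. Explore a component by processing its vertices in order of discovery. At each vertex we add, one at a time, edges through it which contain an undiscovered vertex. If the component has more than $rb$ vertices, then we add at least $b$ edges. The positions of the vertices at which the first $b$ edges are added form a non-decreasing sequence in $[rb]$, and there are at most $2^{(r+1)b}$ such sequences. Given this sequence and the earlier edges, the next edge has at most $D'$ choices with $r-1$ new vertices. By linearity it has at most $rb$ other choices. By Lemma~\ref{lem:nibble}(i), such a component exists with probability at most
\[N2^{(r+1)b}\big(D'(3p)^{r-1}+3prb\big)^b\le N(2^{r+2}\theta)^b\le N^{-r-4}.\]

If there is no such component, then each component of $H_2[X]$ has at most $rbD\le N^\beta$ edges. By (G2), $H_0[X]\cup H_2[X]$ is then a union of $2m$ forests, some of which may be empty. Apply Lemma~\ref{lem:forest} to these forests in turn, each time restricted to the current set. This gives an independent set $X'$ of $H[S]$.

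Reset $X':=\emptyset$ if there was a large component, if $|X|<pN/2$, or if some application kept less than an eighth of the vertices. This happens with probability at most $2N^{-r-3}$. Otherwise $X'$ spans a clique of $G$ on at least $rq$ vertices. By Lemma~\ref{lem:nibble}(ii), every $e\in G[S]$ satisfies
\[\pr(e\In X')=(1\pm N^{-r-1})2^{-2mr}p^r.\]

Now choose the $N$-set $S$ uniformly at random, and put $X':=\emptyset$ if $S$ is not good. By Lemma~\ref{lem:sample}, every $e\in G$ satisfies
\[\pr(e\In X')=(1\pm3N^{-r-1})\pi,\qquad\text{where }\pi:=2^{-2mr}p^r\binom Nr\Big/\binom nr.\]
Give each $rq$-clique $Q$ of $G$ the weight $\E\big[\mathbf 1_{Q\In X'}\binom{|X'|-r}{rq-r}^{-1}\big]$, which is at most $(N/n)^{rq}$. The load of $e$ is $\pr(e\In X')$. After dividing by $(1+3N^{-r-1})\pi$, all loads lie in $[1-6N^{-r-1},1]$ and all weights are $O(n^{r-rq})$. As $6N^{-r-1}\le\binom{rq}{r}^{-1}$, Lemma~\ref{lem:fix} completes the proof.\qed

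\section{Approximate decompositions}\label{sec:approx}

We now pass from fractional decompositions into cliques to approximate decompositions into any $r$-graph of small strong chromatic number.

\begin{lemma}\label{lem:approx}
Let $1/n\ll\gamma\ll\eta,\xi,1/v,1/q$ and $q\ge r$. Let $F^*$ be an $r$-graph on $v>r$ vertices, none isolated, with $\chi(F^*)\le q$. Suppose that an $r$-graph $G$ on $n$ vertices has a fractional $K_{2q}$-decomposition with weights at most $n^{r-2q}/\xi$. Suppose also that some copies of $F^*$ are \emph{blocked}, with at most $\gamma n^{v-r}$ blocked copies containing any one edge. Then $G$ contains edge-disjoint unblocked copies of $F^*$ such that the uncovered edges form an $r$-graph $L$ with $\Delta(L)\le\eta n$.
\end{lemma}

\begin{proof}
An \emph{$(\eta',C)$-weighting} for an $r$-graph $M$ is a function $g\colon V(G)^{V(M)}\to[0,C]$ with two properties. It is supported on homomorphisms from $M$ to $G$. Moreover, for every bijection from an edge of $M$ to an edge of $G$, the average of $g$ over all extensions of this bijection is $1\pm\eta'$. The fractional decomposition gives a $(0,1/\xi)$-weighting for $K_{2q}$.

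Suppose that $M$ is complete multipartite, has two singleton classes $\{a\},\{a'\}$, and has an $(\eta',C)$-weighting $g(x,x',y)$. Here $x,x'$ are the images of $a,a'$. Let $M'$ arise from $M$ by replacing these two classes with one class of size $v$. Put $\sigma:=\eta/(10q)$, and let $N(y)$ be the set of all $x$ such that $(x,y)$ is a homomorphism from $M-a'$. By symmetry of $a$ and $a'$, the function $g_1(x,y):=\E_{x'}g(x,x',y)$ is at most $C|N(y)|/n$. Define
\[g_2(x,y):=\begin{cases}g_1(x,y)+\sigma&\text{if }x\in N(y)\text{ and }|N(y)|\ge\sigma n/C,\\0&\text{otherwise.}\end{cases}\]
Then $|g_2-g_1|\le\sigma$ everywhere, and $\E_xg_2(x,y)$ is either $0$ or at least $\sigma^2/C$. Let
\[g'(x_1,\dots,x_v,y):=\frac{\prod_ig_2(x_i,y)}{(\E_xg_2(x,y))^{v-1}},\]
with $0/0:=0$. Averaging $g'$ over all but one of the $x_i$ gives $g_2$. So $g'$ is an $(\eta'+\sigma,C')$-weighting for $M'$, where $C'$ depends only on $C$, $\sigma$ and $v$.

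After $q$ such steps we have a weighting for $K_q^{\times v}\supseteq F^*$. Averaging over the unused vertices gives an $(\eta/10,C'')$-weighting for $F^*$, where $C''$ does not depend on $n$ or $\gamma$. Give each unblocked copy of $F^*$ the total weight of its embeddings, and select it independently with probability equal to this weight divided by $v!C''$. Non-injective maps and blocked copies contribute only $O(1/n+\gamma)$ to the relative error. So with high probability every edge lies in between $(1-\eta/2)D$ and $D$ selected copies, for some $D=\Theta(n^{v-r})$. Two distinct edges lie in $O(n^{v-r-1})$ common copies.

Apply Theorem~\ref{thm:EGJ}, with $\delta=1/(2v)$, to the hypergraph whose vertices are the edges of $G$ and whose edges are the selected copies. For each $(r-1)$-set $T$ with $|G(T)|\ge\eta n$, use the function which counts the edges of a copy that contain $T$. The resulting matching covers all but at most $\eta|G(T)|$ of the edges containing $T$.
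\end{proof}

\section{Absorbers}\label{sec:absorbers}

In this section $F$ has $f>r$ vertices and $q\ge\max\{\chi(F),2r\}$. Our aim is the following.

\begin{lemma}[Absorbing lemma]\label{lem:absorber}
For every $F$-divisible $r$-graph $L$, there is a light extension $A$ of $V(L)$ such that both $A$ and $A\cup L$ have $F$-decompositions.
\end{lemma}

A \emph{signed $r$-graph} is an $r$-vector $J=J^+-J^-$, where $J^+$ and $J^-$ are edge-disjoint $r$-graphs. Its edges are those of $J^+\cup J^-$. A \emph{signed copy} of $B$ is a vector $\pm\phi(B)$ with $\phi$ injective. An $r$-set \emph{occurs} in a term of a sum if it is an edge of that term. A sum of signed $r$-graphs is \emph{simple} if each $r$-set occurs at most once with each sign. If the vertices are partitioned into classes indexed by $V(F)$, a copy of $F$ is \emph{partite} if it maps each vertex to its own class.

The next lemma makes sums simple. Its proof adapts the clique exchanges of Keevash~\cite{Ke3} and the boosters and hinges of Delcourt, Kelly and Postle~\cite{DKP}. Applying it to octahedra, which play a central role in the theory of integral designs~\cite{GJ}, keeps the number of roots in each step independent of $F$.

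\begin{lemma}\label{lem:simple}
Let $J$ be a signed $r$-graph which is a sum of signed copies of $B$ on a vertex set $V_0$, where either
\begin{enumerate}[label=\rm(\alph*)]
\item $B$ is an $r$-octahedron, or
\item $B=F$ and all these copies are partite with respect to one partition of $V_0$.
\end{enumerate}
Then, after adding new vertices, $J$ is a simple sum of signed copies of $B$ in which the only subsets of $V_0$ that occur are the edges of $J$. In case {\rm(a)}, the other $r$-sets that occur form a light extension of $V_0$. In case {\rm(b)}, the partition can be extended so that all the copies are partite.
\end{lemma}

\begin{proof}
Let $V(B)=[k]$, and let $\alpha_1,\dots,\alpha_k$ be distinct elements of a finite field $\mathbb F$. A polynomial $P$ gives a copy $B_P$ of $B$ on $[k]\times\mathbb F$ via $i\mapsto(i,P(\alpha_i))$. Values at $r$ distinct points determine exactly one polynomial of degree less than $r$, and exactly one monic polynomial of degree $r$. Hence
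\begin{equation}\label{eq:booster}
B_0=\sum_{P\text{ monic},\ \deg P=r}B_P\;-\sum_{P\ne0,\ \deg P<r}B_P,
\end{equation}
and the right side is simple. The subsets of $V(B_0)$ which occur on the right are the edges of $B_0$. Each such edge $e$ occurs in a single term. As a monic polynomial of degree $r$ has at most $r$ roots, this term meets $V(B_0)$ exactly in $e$. To \emph{expand} a signed copy $\pm\phi(B)$ means to replace it with $\pm$ the right side of \eqref{eq:booster}, where $(i,0)$ is identified with $\phi(i)$ and all other vertices are new.

For each $r$-set $e\In V_0$, pair up its occurrences in the given sum so that paired occurrences have opposite signs. One occurrence remains unpaired if $e$ is an edge of $J$, and none otherwise. Now expand every term. The new sum is simple, except on subsets of $V_0$.

A pair of occurrences of $e$ now lies in two terms $c$ and $-c'$ with $V(c)\cap V(c')=e$. We can write $c=\sigma\phi(B)$ and $c'=\sigma\phi'(B)$ with the same sign $\sigma$, and with $\phi^{-1}=\phi'^{-1}$ on $e$. In case (b) this holds because the copies are partite. In case (a) it holds because both $c$ and $c'$ have the form $\sigma\prod_{u\in e}(u-u')$.

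Expand $c$ and $-c'$. Identify the vertices of the two new terms containing $e$, according to their first coordinates. These two terms then cancel, and we delete them. The remaining terms have sum $c-c'$, and $e$ occurs in none of them. Each other edge of $c$ or $c'$ occurs once, with the same sign as before. Every further $r$-set that occurs contains a vertex added in this operation, and it occurs once with each sign. (For an edge of the deleted terms, one occurrence survives in each of the two expansions.)

Doing this for every pair gives the required simple sum. In case (a), each operation is attached to at most $4r$ existing vertices, and the first coordinate colours its new vertices with $2r\le q$ colours. So it is a light step. In case (b), we put each new vertex in the class given by its first coordinate.
\end{proof}

\begin{lemma}\label{lem:gadget}
Let $J=\omega\cdot\psi(F(T))$ be as in \eqref{eq:oct}, with $0\le k\le r$. There is an $r$-graph $A_J$, each edge of which contains a vertex outside $V(\omega)\cup\mathrm{Im}(\psi)$, such that $A_J\cup J^+$ and $A_J\cup J^-$ have $F$-decompositions. Moreover, the edges of $A_J\cup J^+\cup J^-$ not contained in $V(\omega)$ form a light extension of $V(\omega)$.
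\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:simple}(b) to the sum \eqref{eq:oct}, and let $A_J$ consist of the $r$-sets which occur twice. The positive terms decompose $A_J\cup J^+$ and the negative terms decompose $A_J\cup J^-$. All terms are partite, so a strong colouring of $F$ shows that all vertices outside $V(\omega)$ can be added in one light step.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:absorber}]
Call a vector $\omega\cdot\phi(F(T))$ as in \eqref{eq:oct} a \emph{$k$-piece}, where $k=|T|$. So $0$-pieces are copies of $F$, and $r$-pieces are $r$-octahedra. By Fact~\ref{fact:integral}, $L$ is a signed sum of $0$-pieces after we add some isolated vertices, which is a light step.

For $k=0,\dots,r-1$ in turn, we treat each $k$-piece $\omega\cdot\phi(F(T))$ in the current sum as follows. Let $\psi$ map $V(F)\sm T=\{v_1,\dots,v_{f-k}\}$ to new vertices. Let $J:=\omega\cdot\psi(F(T))$, and take $A_J$ from Lemma~\ref{lem:gadget}, using further new vertices. Let $\phi_i$ agree with $\psi$ on $v_1,\dots,v_i$ and with $\phi$ elsewhere. Then
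\[\omega\cdot\phi(F(T))=J+\sum_{i=1}^{f-k}\omega\cdot(\phi(v_i)-\psi(v_i))\cdot\phi_i(F(T\cup\{v_i\})),\]
and each non-zero term of the last sum is a $(k+1)$-piece. We make this substitution and do not change the term $J$ again.

At the end, $L=\sum_j\pm J_j+J'$, where the $J_j$ are the terms we kept and $J'$ is a sum of signed $r$-octahedra. Every edge of $J_j$ or $A_{J_j}$ contains a vertex which was new when $J_j$ was chosen. So $L$, the $J_j$ and the $A_{J_j}$ are pairwise edge-disjoint, and $J'$ is a signed $r$-graph.

By Lemma~\ref{lem:simple}(a), with $V_0$ the current vertex set, $J'$ is a simple sum $\sum_iO_i$ of $r$-octahedra. For each $O_i$ take $A_{O_i}$ from Lemma~\ref{lem:gadget}, again using new vertices. The sum
\[L=\sum_j\pm J_j+\sum_iO_i\]
is simple. Indeed, an edge of $L$ occurs once, with positive sign. An edge of $J_j$ occurs in $\pm J_j$ and, with the opposite sign, in exactly one $O_i$. Any other $r$-set can occur only in the $O_i$.

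Let $A$ be the union of $A_M\cup M^-$ over all terms $M$ of this sum, where $A_{-J}:=A_J$. This union is edge-disjoint, and $A\cup L$ is the edge-disjoint union of the $A_M\cup M^+$. So both $A$ and $A\cup L$ have $F$-decompositions. Every edge of $A$ was added in one of the light steps above, so $A$ is a light extension of $V(L)$.
\end{proof}

\section{Achieving divisibility}\label{sec:div}

We now show how to make a vector $t$-null by subtracting a sparse $F$-decomposable subgraph of the host. We follow the degree shifting procedure of~\cite[Section~9]{GKLO}, but we use shifters which are light extensions. In this section $F$ may be a single edge.

\begin{lemma}\label{lem:div}
Let $\xi>0$ and $\chi(F)\le q$, and let $t$ be admissible for $F$. There is $C$ such that the following holds for $0<\rho\le1/C$ and sufficiently large $n$. Let $G$ be an $r$-graph on $n$ vertices which satisfies {\rm(R1)}, let $Y\In G$ with $\Delta(Y)\le\rho n$, and let $J$ be an $F$-divisible $r$-vector on $V(G)$. Then there is an $F$-decomposable $D\In G-Y$ with $\Delta(D)\le C\rho n$ such that $J-D$ is $t$-null.
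\end{lemma}

\begin{proof}
Let $0\le k<r$ and $h:=Deg(F)_k$, and let $\omega$ be a $k$-octahedron. We first construct a \emph{shifter} $S_\omega$. Choose integers $a_T$ with $\sum_Ta_T|F(T)|=h$, where $T$ ranges over the $k$-subsets of edges of $F$. For each $T$, take an injection $\psi_T$ from $V(F)\sm T$ to new vertices, and let $F_{T,c}$ be the copies of $F$ in \eqref{eq:oct}. Choose $m_{T,c}\in[t]$ with
\[m_{T,c}\equiv-(-1)^{c_1+\dots+c_k}a_T\pmod t.\]
Extend $F_{T,c}$ to $m_{T,c}$ copies of $F^{\times t}$ in which it is a block, each time using new vertices. Delete the edges of $F_{T,c}$ from these copies, and let $S_\omega$ be the union of all the resulting $r$-graphs.

This union is edge-disjoint, so $S_\omega$ is $F$-decomposable by Fact~\ref{fact:blocks}. It is a light extension of $V(\omega)$, and none of its edges contains a pair $u_i^0,u_i^1$. Modulo $t$, its degrees agree with those of $\sum_Ta_T\,\omega\cdot\psi_T(F(T))$. In this vector, a set which misses some pair $\{u_i^0,u_i^1\}$ has degree zero. So the $i$-degrees of $S_\omega$ are divisible by $t$ for $i<k$, and every $k$-set $S$ has degree congruent to $h\omega(S)$.

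We choose $D=D_0\cup\dots\cup D_{r-1}$ in stages. Suppose that $J_k:=J-\sum_{i<k}D_i$ has all $i$-degrees divisible by $t$ for $i<k$. As $J_k$ is $F$-divisible, Lemma~\ref{lem:balancer} applies with $h=Deg(F)_k$ and gives $k$-octahedra $\omega_1,\dots,\omega_m$. Let $\cZ_j$ be the complex of all subsets of edges of $\omega_j$. A set $T$ belongs to $O(n^{k-|T|})$ of these complexes, so they form a $\rho$-bounded list. By Lemmas~\ref{lem:light} and~\ref{lem:greedy}, we can embed the shifters $S_{\omega_j}$ edge-disjointly in $G-Y-\bigcup_{i<k}D_i$ so that their union $D_k$ has $\Delta(D_k)=O(\rho n)$. Then $J_k-D_k$ has all $i$-degrees divisible by $t$ for $i\le k$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:robust}}
By Fact~\ref{fact:integral}, we can fix $q^*>r$ such that $K_{q^*}$ is $F$-divisible. Let $t$ be admissible for $F$ and divisible by $\binom{q^*-i}{r-i}$ for all $i<r$. Then every $t$-null $r$-graph is $K_{q^*}$-divisible. Put $F^*:=F^{\times t}$ and $v:=tf$. Choose $\eta,\rho,\xi'$ with
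\[1/n\ll\gamma\ll\eta\ll\rho\ll\xi'\ll\xi,1/f,1/q.\]
Implicit constants below depend only on $F$, $q$ and $\xi$. Let $G$ be as in the theorem.

\step{Step 1: Reserving edges.}
Fix an edge of $F^*$. An \emph{extension} of $e\in G$ is an embedding of $F^*$ in $G$ which maps this edge to $e$ in a fixed way. By Lemma~\ref{lem:light}, every $e\in G$ has at least $\xi'n^{v-r}$ extensions. Let $X$ contain each edge of $G$ independently with probability $\rho$. An $r$-set with $j\ge1$ vertices outside $e$ is used by $O(n^{v-r-j})$ extensions of $e$. By the inequalities of Chernoff and McDiarmid, we can thus fix $X$ such that $\Delta(X)\le2\rho n$ and every $e\in G$ has at least $\rho^{|F^*|}\xi'n^{v-r}/2$ extensions whose other edges lie in $X$.

\step{Step 2: An absorber for $X$.}
Apply Theorem~\ref{thm:DP}, with $q^*$ in the role of $q$, to obtain $A$ and $\cK$ in the complete $r$-graph on $V(G)$. The edges of $A$ need not lie in $G$, and the cliques in $\cK$ need not be $F$-decomposable. As in~\cite{DP,HP}, we repair this with fake edges and private absorbers.

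For $e\in A$, a \emph{fake edge} $\hat e$ arises by taking $t-1$ copies of $F$ which have the edge $e$ in common and are otherwise vertex-disjoint, and then deleting $e$. This is a light extension of the set $e$. The vector $\hat e-e$ is a sum of copies of $F$ minus $te$, so it is $F$-divisible. For $e\in X$ put $\hat e:=e$.

We embed the fake edges in $G-X$ while maintaining sets $Z_K\supseteq V(K)$ for $K\in\cK$, whose power sets form an $O(\rho)$-bounded list. Initially $Z_K:=V(K)$, and boundedness follows from Theorem~\ref{thm:DP}. Colour $A$ with $O(1)$ colours so that no $K\in\cK$ contains two edges of $A$ of the same colour, and treat the colours in turn.

For an edge $e$ of the current colour, let $\cZ_e$ consist of the subsets of size less than $r$ of the sets $Z_K$ with $e\in K\in\cK$. Each $K$ contributes to at most one $\cZ_e$, so these complexes are $O(\rho)$-bounded. By Lemmas~\ref{lem:light} and~\ref{lem:greedy}, we can embed the $\hat e$ edge-disjointly in $G$, avoiding $X$ and all earlier fake edges. We then add the new vertices of $\hat e$ to each $Z_K$ with $e\in K$. As $e$ lies in $O(1)$ members of $\cK$, Lemma~\ref{lem:greedy}(ii) shows that boundedness is preserved. At the end, $\hat A:=\bigcup_{e\in A}\hat e$ satisfies $\Delta(\hat A)=O(\rho n)$.

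For $K\in\cK$, let $\hat K:=\bigcup_{e\in K}\hat e$. This is an $F$-divisible $r$-graph on the set $Z_K$, which has bounded size. Lemma~\ref{lem:absorber} gives a light extension $A_K$ of $Z_K$ such that $A_K$ and $A_K\cup\hat K$ have $F$-decompositions. Only boundedly many isomorphism types arise. By Lemmas~\ref{lem:light} and~\ref{lem:greedy}, we can embed the $A_K$ edge-disjointly in $G-X-\hat A$ so that $A^*:=\hat A\cup\bigcup_KA_K$ has $\Delta(A^*)=O(\rho n)$. For every $t$-null $L\In X$,
\begin{equation}\label{eq:absorb}
A^*\cup L=\bigcup_{K\in\cK(L)}(A_K\cup\hat K)\;\cup\bigcup_{K\in\cK\sm\cK(L)}A_K
\end{equation}
is an edge-disjoint union, and so it has an $F$-decomposition. In particular, $A^*$ has one.

\step{Step 3: Divisibility.}
The vector $\lambda G-A^*$ is $F$-divisible. By Lemma~\ref{lem:div}, there is an $F$-decomposable $D\In G-X-A^*$ with $\Delta(D)=O(\rho n)$ such that $\lambda G-A^*-D$ is $t$-null.

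\step{Step 4: Covering the remaining edges.}
Fix $F$-decompositions of $D$ and of all $A_K$ and $A_K\cup\hat K$, and declare their members \emph{taken}. Each edge lies in $O(1)$ of these copies. We will now choose copies of $F^*$ in edge-disjoint batches. After each batch, the blocks of its copies also become taken. Each edge will lie in at most $\lambda+O(1)\le2\gamma n^{f-r}$ taken copies.

Call a copy of $F^*$ \emph{blocked} if it is the image of an embedding which maps some block to a taken copy. Consider such an embedding whose image contains a given edge $e$, and the taken copy $F'$ in it. The set $T:=e\cap V(F')$ lies in an edge of $F'$. Given $T$, there are at most $n^{r-|T|}\cdot2\gamma n^{f-r}$ choices for $F'$, and at most $n^{v-f-r+|T|}$ for the other vertices. So each edge always lies in $O(\gamma n^{v-r})$ blocked copies. We will use only unblocked copies.

Let $G_i:=G$ for $1\le i<\lambda$, let $G_\lambda:=G-A^*-D-X$, and let $L_0:=\emptyset$. For $i=1,\dots,\lambda$ we find $L_i\In G_i$ with $\Delta(L_i)\le\eta n$ such that the copies of $F^*$ chosen so far have sum $G_1+\dots+G_i-L_i$. We do this in two batches.

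First we use Lemma~\ref{lem:greedy} to choose edge-disjoint unblocked extensions of all edges of $L_{i-1}$, whose other edges lie in $G_i-L_{i-1}$. Here the complex of an edge consists of its proper subsets, and the forbidden $r$-graph is $L_{i-1}\cup(G-G_i)$. These other edges form a subgraph $Y_i\In G_i$ with $\Delta(Y_i)=O(\rho n)$. By (R2), we can then apply Lemma~\ref{lem:approx} to $G_i-Y_i$. We let $L_i$ be its leftover.

Finally, by Step~1 and Lemma~\ref{lem:greedy}, and since $\gamma\ll\eta\ll\rho$, we can choose edge-disjoint unblocked extensions of all edges of $L_\lambda$ whose other edges lie in $X$. Let $L$ be the unused part of $X$. Then $L$ equals $\lambda G-A^*-D$ minus the sum of all chosen copies of $F^*$. By Fact~\ref{fact:blocks}, $L$ is $t$-null, so \eqref{eq:absorb} decomposes $A^*\cup L$. This decomposition, the decomposition of $D$ and the blocks of the chosen copies of $F^*$ together cover every edge of $G$ exactly $\lambda$ times. By construction, all these copies of $F$ are distinct.\qed

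\subsection{Proofs of Theorems~\ref{thm:mindeg} and~\ref{thm:typical} and of Corollary~\ref{cor:order}}
For the two theorems, let $q:=2\chi(F)\ge2r$. By Theorem~\ref{thm:robust}, it suffices to show that $G$ is $(\xi,q)$-robust for some $\xi>0$ which does not depend on $n$.

\begin{proof}[Proof of Theorem~\ref{thm:mindeg}]
Let $c$ be as in Theorem~\ref{thm:frac}. Choose $c_r$ so small that, for all $\chi\ge r$, the number $\alpha:=c_r\log\chi/\chi^{r-1}$ satisfies $2^{4r+1}\alpha\le c\log(2q)/(2q)^{r-1}$. Theorem~\ref{thm:frac}, applied with $2q$, gives (R2) for sufficiently small $\xi$.

For (R1), let $|Z|\le4r$. Define an $r$-graph $G'$ on $(V(G)\sm Z)\cup e^*$, where $e^*$ is a set of $r$ new vertices. An $r$-set $e$ is a non-edge of $G'$ precisely if $e\ne e^*$ and $(e\sm e^*)\cup Z'\notin G$ for some $Z'\In Z$ with $|Z'|=|e\cap e^*|$. The complement of $G'$ has maximum degree at most $2^{4r}\alpha n+r$. By Theorem~\ref{thm:frac}, $G'$ has a fractional $K_{2q}$-decomposition with weights $O(n^{r-2q})$. So the edge $e^*$ lies in $\Omega(n^{2q-r})$ copies of $K_{2q}$, and hence in $\Omega(n^q)$ copies of $K_{q+r}$. Deleting $e^*$ from their vertex sets gives the sets $Q$ required in (R1).
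\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Let $q':=2rq$, so that $h=(q')^{r-1}$ and $c=(q')^{-r-2}$. As $h\ge\binom{q+4r}{r-1}$, we obtain (R1) by choosing the vertices of $Q$ one at a time. If $\Delta(Y)\le cp^hn/h$, then $G-Y$ is $(2c,h,p)$-typical. Each of its edges then lies in
\[(1\pm2c)^{q'-r}p^{\binom{q'}{r}-1}\frac{n^{q'-r}}{(q'-r)!}\]
copies of $K_{q'}$. The ratio of any two of these numbers is at least $1-4cq'\ge1-\binom{q'}{r}^{-1}$. So Lemma~\ref{lem:fix}, applied with $2q$ to a suitable constant weighting, gives (R2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Theorems~\ref{thm:mindeg} and~\ref{thm:frac} give the upper bounds on $\delta_{K_q}$ and $\delta^*_{K_q}$. For factors, add to $G$ a set $T$ of $r-1$ new vertices and all $r$-sets meeting $T$. In a fractional $K_{q+r-1}$-decomposition of this $r$-graph, the cliques containing $T$ yield a fractional $K_q$-factor of $G$. So Theorem~\ref{thm:frac} bounds the threshold for fractional factors as required. By a theorem of Lang~\cite{La} and the bound on the divisibility barrier in~\cite[Section~1.3]{DHLP}, the threshold for factors is at most the maximum of this fractional threshold and $1-c'_r\log q/q^{r-1}$, for some $c'_r>0$.

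For the lower bounds we may assume that $q$ is large in terms of $r$. Take a large $K_q$-free $r$-graph $G$ on $n$ vertices as in \eqref{eq:lower}. It has no fractional $K_q$-decomposition. After deleting fewer than $q$ vertices, it has order divisible by $q$ and no $K_q$-factor. Finally, choosing vertices greedily shows that $G$ satisfies (R1) with $r$ in place of $q$. Apply Lemma~\ref{lem:div} with $F$ a single edge, $J=G$ and a suitable $t$. For arbitrarily small $\rho>0$, this gives a $K_q$-divisible subgraph of $G$ with minimum degree at least $\delta(G)-\rho n$. This subgraph has no $K_q$-decomposition.
\end{proof}

\end{document}
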